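\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\bG}{\mathbf G}\newcommand{\bP}{\mathbf P}
\newcommand{\bS}{\mathbf S}
\newcommand{\fg}{\mathfrak g}\newcommand{\fa}{\mathfrak a}
\newcommand{\cL}{\mathcal L}\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}\newcommand{\cO}{\mathcal O}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\Ad}{Ad}
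\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}

\title[Counting integral orbits in arbitrary representations]
{Counting integral orbits in arbitrary representations of semisimple groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every rational representation of a semisimple group, we prove that
Siegel's mean value formula holds asymptotically, with a power saving, once
an explicit thin set of vectors is discarded. We determine exactly when it is
enough to discard a proper subvariety. If the representation has a stable
vector, this gives the asymptotic number of integral orbits with bounded
invariants outside the thin set.

As an application, we count the smooth plane curves over $\Q$ of any degree
$d\ge4$ that have no rational flex, up to projective equivalence and ordered
by their invariants.
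\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
Let $\bG$ be a connected semisimple group over $\Q$, let $\Gamma$ be an
arithmetic subgroup, and let $\cL$ be a $\Gamma$-stable lattice in a rational
representation $V$ of $\bG$. By Borel and Harish-Chandra \cite{BHC}, a closed
$\bG$-orbit contains only finitely many $\Gamma$-orbits of $\cL$. The basic
counting problem of arithmetic invariant theory, which for binary quadratic
forms goes back to Gauss, is the following.

(Q) How many $\Gamma$-orbits in $\cL$ have invariants of height at most $X$?\\
Averaging over $G/\Gamma$, where $G=\bG(\R)$, turns this into a count of the
points of the lattices $g\cL$ in a large region. That count has two parts.

(Q1) What is the contribution of a compact part of $G/\Gamma$?

(Q2) What is the contribution of the cusp?

The answer to (Q1) is a volume. The difficulty lies in (Q2). The cusp can
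contain far more points than the volume predicts, and one has to show that
nearly all of them are of a special kind. This step is known as \emph{cutting
off the cusp}.

It has been carried out for many individual representations. Siegel treated
the standard representation of $\SL_n$ \cite{Sie45} and quadratic forms
\cite{Sie44}, and Davenport \cite{DavC} treated binary cubic forms. Bhargava's
counts of quartic and quintic fields \cite{Bha05,Bha10} introduced the
averaging method that we use. There followed binary quartic and ternary cubic
forms \cite{BS1,BS2}, binary forms of any degree \cite{BY}, and a number of
representations arising from graded Lie algebras \cite{BG,Tho,RT,Lag}. In these
works the cusp is controlled by inequalities among the weights of the given
representation. They are checked case by case, sometimes by computer. For forms
in three or more variables, we know of an answer to (Q) only for quadratic
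forms and ternary cubics.

General results have required strong hypotheses. Weil \cite{Wei} gave a
criterion for the average over $G/\Gamma$ to converge, which fails for most
representations. For prehomogeneous spaces there is the theory of zeta
functions \cite{SS,Sai}, in which Yukie \cite{Yuk} used the stratification of
the unstable locus. In that setting Finis and Lapid \cite{FL} proved a general
convergence theorem, traced the boundary terms to certain special subspaces,
and found the residue at the rightmost pole in some cases. Their subspaces are
the closest predecessors known to us of the critical subspaces defined below.

In this paper we cut off the cusp for all $\bG$ and all $V$ by a single
argument. The answer to (Q) has the shape of Manin's conjecture: the volume
heuristic is correct outside a thin set.

\subsection{Statement of the main results}
Let $n=\dim V\ge1$, and let $\mu$ be the invariant probability measure on
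$G/\Gamma$. Fix a maximal $\Q$-split torus $\bS$ and a minimal parabolic
$\Q$-subgroup $\bP_0\supset\bS$. Put $\fa=\operatorname{Lie}\bS(\R)$, and let
$\fa^+$ be the closed cone on which the roots of $\bP_0$ are non-negative. For
a representation $W$ of $\bG$, for $\lambda\in\fa$ and for $r\in\R$, let
$W_r(\lambda)$ be the sum of the weight spaces $W_\chi$ of $\bS$ with
$\chi(\lambda)=r$. Define $W_{\ge r}(\lambda)$, $W_{<r}(\lambda)$ and
$W_{>r}(\lambda)$ similarly. These subspaces are defined over $\Q$. We write
$\fg$ for the adjoint representation.

\begin{definition}\label{def:pair}
A \emph{pair} is an element $(s,\lambda)$ with $s\ge0$ and
$\lambda\in\fa^+\setminus\{0\}$. It is
\begin{enumerate}
\item \emph{degenerate} if $\bG\cdot V_{\ge-s}(\lambda)$ is not Zariski dense
in $V$;
\item \emph{critical} if there is a rational vector $v\in V_{-s}(\lambda)$ for
which $\xi\mapsto\xi v$ is a bijection from $\fg_{<0}(\lambda)$ onto
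$V_{<-s}(\lambda)$.
\end{enumerate}
The \emph{exceptional set} $\cE\subset V(\Q)$ is the union of the sets
$\bG(\Q)\cdot V_{\ge-s}(\lambda)(\Q)$ over all degenerate or critical pairs.
\end{definition}

Only finitely many subspaces occur in this union. For binary cubic forms, $\cE$
is the set of reducible forms. Recall that a subset of $V(\Q)$ is \emph{thin}
if it lies in a finite union of proper subvarieties and of sets $\pi(W(\Q))$,
where $W$ is an irreducible $\Q$-variety and $\pi\colon W\to V$ is dominant and
generically finite of degree at least two.

To allow congruence conditions, from now on $\cL\subset V(\Q)$ is any non-empty
$\Gamma$-stable finite union of cosets of a lattice. Let $\kappa>0$ be its
density with respect to a fixed Lebesgue measure $\vol$ on $V(\R)$. For a
$\Gamma$-stable set $A\subset\cL$ and a bounded set $B\subset V(\R)$, put
\[
\Theta_A(g\Gamma,B)=\#\{v\in A: gv\in B\}.
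\]

\begin{thm}\label{thm:mean}
The set $\cE$ is thin. There is $\delta=\delta(\bG,V)>0$ such that for every
$\Gamma$-stable thin set $Z\supset\cE$, every bounded semialgebraic
$B\subset V(\R)$ and all $X\ge2$,
\[
\int_{G/\Gamma}\bigl|\Theta_{\cL\setminus Z}(x,XB)-\kappa\vol(B)X^n\bigr|
\,d\mu(x)\ll X^{n-\delta}.
\]
\end{thm}

The next theorem shows that critical pairs are a real obstruction.

\begin{thm}\label{thm:sharp}
Let $\cL$ be a lattice and $B$ a bounded semialgebraic neighbourhood of $0$.
The following are equivalent.
\begin{enumerate}
\item There is a $\bG$-stable closed subvariety $Y\ne V$ such that
\[
\int_{G/\Gamma}\Theta_{\cL\setminus Y}(x,XB)\,d\mu(x)\sim\kappa\vol(B)X^n
\quad\text{as }X\to\infty.
\]
\item No pair is critical.
\end{enumerate}
\end{thm}

We turn to (Q). A vector is \emph{stable} if its $\bG$-orbit is closed and its
stabilizer is finite. The stable vectors form a Zariski open set
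$V^{\mathrm{st}}$. Choose homogeneous generators $I_j$, of degrees $d_j>0$, of
the ring of invariants, and define the height
\[
H(v)=\max_j|I_j(v)|^{1/d_j}.
\]
For a $G$-stable set $\cR\subset V^{\mathrm{st}}(\R)$, let $N_A(\cR)$ be the
number of $\Gamma$-orbits in $A\cap\cR$, the orbit of $v$ having weight
$1/|\Gamma_v|$.

Fix a Cartan decomposition $G=K\exp\mathfrak p$. Fix a Euclidean norm on
$V(\R)$ for which $K$ acts by isometries and $\mathfrak p$ by symmetric
operators. For stable $v$, the function $g\mapsto\norm{gv}$ attains its minimum
on a single coset $Kg_v$ (see Lemma~\ref{lem:KN}). The point
$Kg_v\Gamma\in K\backslash G/\Gamma$ depends only on $\Gamma v$, and we call it
the \emph{reduction point}.

\begin{thm}\label{thm:orbits}
Suppose that $\bG\ne1$ and $V^{\mathrm{st}}\neq\emptyset$. Let
$\cR\subset V^{\mathrm{st}}(\R)$ be a $G$-stable semialgebraic set of positive
measure on which $H$ is bounded.
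\begin{enumerate}
\item There is $c(\cR)>0$ such that, for every $\Gamma$-stable thin set
$Z\supset\cE$,
\[
N_{\cL\setminus Z}(X\cR)=\kappa\,c(\cR)X^n+O(X^{n-\delta}).
\]
The reduction points of these orbits become equidistributed in
$K\backslash G/\Gamma$ as $X\to\infty$.
\item There is a $\bG$-stable closed subvariety $Y_0\ne V$ with
$N_{\cL\setminus Y_0}(X\cR)\ll X^n(\log X)^{\dim\bS}$.
\item Suppose that some pair is critical, that $\cL$ is a lattice, and that
$\cR=\{v\in V^{\mathrm{st}}(\R):H(v)\le1\}$. Then
$N_{(\cL\cap\cE)\setminus Y}(X\cR)\gg X^n$ for large $X$, for every
$\bG$-stable closed subvariety $Y\ne V$.
\end{enumerate}
\end{thm}

The constant $c(\cR)$ is the volume \eqref{eq:const}. The equidistribution in
(1) is the general form of a phenomenon known for the shapes of number fields
of small degree \cite{BH}. Theorem~\ref{thm:mean} also applies when the
stabilizers are infinite.

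\begin{cor}\label{cor:phv}
Let $F$ be a non-constant homogeneous invariant such that
$\bG\times\mathbb G_m$ is transitive on $\{F\ne0\}$. Let $v_0\in V(\R)$ with
$|F(v_0)|=1$, and put $\cO=\R_{>0}\cdot Gv_0$. Give the stabilizers $G_v$,
$v\in\cO$, Haar measures that correspond under conjugation. Then there is $c>0$
such that, for $Z$ as above,
\[
\sum_{\substack{v\in\Gamma\backslash((\cL\setminus Z)\cap\cO)\\
|F(v)|\le X^{\deg F}}}\vol(G_v/\Gamma_v)=cX^n+O(X^{n-\delta}).
\]
\end{cor}

One step of our proof resembles the work of Shah and Yang \cite{SY} on a different
problem, the equidistribution of translates of degenerate manifolds. They meet
a rational vector that stays bounded along a divergent family in $G$, in a
representation over which they have no control. Using Kempf's theory of
instability \cite{Kem}, they pass to an unstable vector $v$ and compare it with
a highest weight vector $w$, by an inequality $\norm{gw}\ll\norm{gv}^\beta$
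valid on all of $G$ \cite[Proposition~2.2 and Corollary~2.5]{SY}. After that
the original representation plays no role.

We consider the lattice vectors that stay in $XB$ while $g$ runs into
the cusp in a direction $\lambda$. A tangent space computation shows that,
unless the pair is degenerate, the cusp carries no more points than the main
term. It also shows that equality produces the vector $v$ of
Definition~\ref{def:pair}, which is unstable when $s>0$. If the vectors in that
part of the cusp did not form a thin set, then $v$ would dominate a highest
weight vector $w$ for the parabolic subgroup of $\lambda$. This is impossible,
since $\lambda$ expands $w$ and does not expand $v$. The tangent space
computation is related to the dimension count for the strata of the null cone
\cite{Hes}. The vector $v$ plays the part of the regular nilpotent element in
the Kostant sections of \cite{Tho,RT,Lag}. The appearance of covers of degree
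at least two parallels the exceptional sets in Manin's conjecture \cite{LST}.

\begin{remark}
We do not obtain an asymptotic formula for the exceptional orbits; see
\cite{SSSW} for cases where this is known. We have not optimized $\delta$, and
better error terms are available in the classical cases. To describe $\cE$ in
arithmetic terms is a separate, finite, problem for each $V$.
\end{remark}

\subsection{An application to plane curves}
Let $V$ be the space of ternary forms of degree $d\ge3$, so that
$n=(d+1)(d+2)/2$, and let $\bG=\SL_3$. A form is \emph{smooth} if it defines a
smooth curve. For a smooth plane curve $C$ over $\Q$, let $H(C)$ be the least
height of an integral equation of a curve that is $\PGL_3(\Q)$-equivalent to
$C$.

\begin{thm}\label{thm:curves}
\begin{enumerate}
\item The weighted number of $\SL_3(\Z)$-orbits of smooth integral forms of
height at most $X$ with no rational flex is $cX^n+O(X^{n-\delta})$, where
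$c>0$. The number of those with a rational flex is $\gg X^n$.
\item Let $d\ge4$. The number of $\PGL_3(\Q)$-classes of smooth plane curves
$C$ of degree $d$ over $\Q$ with $H(C)\le X$ and no rational flex is asymptotic
to $c_dX^n$, where $c_d>0$.
\end{enumerate}
\end{thm}

For $d=3$ the asymptotic formula in (1) is due to Bhargava and Shankar
\cite{BS2}. For $d=4$, part (2) counts the non-hyperelliptic curves of genus
three over $\Q$ without a rational Weierstrass point, and the answer is
$c_4X^{15}$.

\subsection{Notation}
We fix a norm on $\fa$ and write $2\rho$ for the sum of the roots of $\bP_0$,
with multiplicities. Since $\bG$ is semisimple, $\rho(\lambda)\asymp
\norm\lambda$ on $\fa^+$, and the weights of any representation sum to zero.
For $\lambda\in\fa^+$, the subalgebra $\fg_{\ge0}(\lambda)$ belongs to a
parabolic $\Q$-subgroup $\bP(\lambda)$, which preserves every
$V_{\ge r}(\lambda)$. We omit $\lambda$ when it is fixed. Implied constants may
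depend on $\bG,\Gamma,V,\cL,Z,Y,B$ and $\cR$, but not on $X$.

\section{Instability and critical subspaces}\label{sec:git}

In this section we prove that $\cE$ is thin, and we establish the inequality
that will control the cusp. No arithmetic is involved.

\subsection{The excess of a pair}
Let $\chi_1,\dots,\chi_n$ be the weights of $\bS$ on $V$, with multiplicities.
The \emph{excess} of a pair is
\begin{equation}\label{eq:excess}
\begin{split}
E(s,\lambda)&=\sum_{i=1}^n\max\bigl(0,-s-\chi_i(\lambda)\bigr)-2\rho(\lambda)\\
&=\int_0^\infty\bigl(\dim V_{<-s-r}(\lambda)-\dim\fg_{<-r}(\lambda)\bigr)\,dr .
\end{split}
\end{equation}
It is continuous and positively homogeneous in $(s,\lambda)$. The condition
that $E(0,\lambda)<0$ for all $\lambda$ is Weil's criterion.

\begin{lem}\label{lem:excess}
If $(s,\lambda)$ is not degenerate, then $E(s,\lambda)\le0$. A pair is critical
if and only if it is not degenerate and $E(s,\lambda)=0$.
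\end{lem}

\begin{proof}
Suppose that the pair is not degenerate. The map $\bG\times V_{\ge-s}\to V$ is
dominant, so it is smooth on a dense open set, and this set is stable under
left translation by $\bG$. Hence there is a rational $u\in V_{\ge-s}$ with
\[
\fg u+V_{\ge-s}=V.
\]
Let $r\ge0$. Both $\fg_{\ge-r}u$ and $V_{\ge-s}$ lie in $V_{\ge-s-r}$.
Therefore $\xi\mapsto\xi u$ induces a surjection
\[
T_r\colon\fg/\fg_{\ge-r}\longrightarrow V/V_{\ge-s-r}.
\]
So the integrand in \eqref{eq:excess} is non-positive, and $E(s,\lambda)\le0$.

Suppose also that $E(s,\lambda)=0$. The integrand is a right-continuous step
function, so it vanishes identically and every $T_r$ is bijective. Let $v$ be
the component of $u$ in $V_{-s}$. Given $r>0$, take $r'<r$ so close to $r$ that
$\fg_{\ge-r'}=\fg_{>-r}$ and $V_{\ge-s-r'}=V_{>-s-r}$. The kernels of the
projections
\[
\fg/\fg_{\ge-r'}\to\fg/\fg_{\ge-r},\qquad V/V_{\ge-s-r'}\to V/V_{\ge-s-r}
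\]
are $\fg_{-r}$ and $V_{-s-r}$. As $T_r$ and $T_{r'}$ are bijective, $T_{r'}$
restricts to a bijection between these kernels. This restriction is
$\xi\mapsto\xi v$. Summing over $r>0$, we see that the pair is critical.

Conversely, let $v$ be as in Definition~\ref{def:pair}. Then
$\fg v+V_{\ge-s}=V$, so the pair is not degenerate. Moreover $\xi\mapsto\xi v$
maps $\fg_{-r}$ bijectively onto $V_{-s-r}$ for each $r>0$, so
$E(s,\lambda)=0$.
\end{proof}

\subsection{Comparison with a highest weight vector}
The following lemma is our counterpart of \cite[Corollary~2.5]{SY}. There the
parabolic subgroup is supplied by Kempf's theorem. Here it is supplied by a
rational map.

\begin{lem}\label{lem:dominate}
Let $\bP$ be a parabolic $\Q$-subgroup of dimension $p$, and let $w$ be a
highest weight vector in $\bigwedge^p\fg$ spanning
$\bigwedge^p\operatorname{Lie}\bP$. Let
$\varphi\colon V\dashrightarrow\bG/\bP$ be a rational map that is
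$\bG$-equivariant and invariant under scalars. Suppose that $\varphi$ is
regular at $v\in V(\R)$ and that $\varphi(v)$ is the identity coset. Then there
is $k\ge0$ such that
\[
\norm{gw}\ll\norm{gv}^k\qquad\text{for all }g\in G.
\]
\end{lem}

\begin{proof}
We work over $\C$. Compose $\varphi$ with the morphism $g\bP\mapsto[gw]$ to the
projective space of $\bigwedge^p\fg$. The result is given by a polynomial map
$f\colon V\to\bigwedge^p\fg$ whose coordinates have no common factor. Since
$\C[V]$ is factorial, $f$ is unique up to a constant, and $f$ does not vanish
at any point where the rational map is regular. In particular $f(v)$ is a
non-zero multiple of $w$.

By uniqueness, $f(gu)=\psi(g)\,gf(u)$ for a character $\psi$ of $\bG$, which is
trivial because $\bG$ is semisimple. In the same way $f(tu)$ is a constant
multiple of $f(u)$ for each $t\in\C^\times$, so $f$ is homogeneous, of degree
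$k$ say. Thus $\norm{gw}\asymp\norm{f(gv)}\ll\norm{gv}^k$.
\end{proof}

For a pair $(s,\lambda)$, put $\bP=\bP(\lambda)$ and
\[
W_{s,\lambda}=\{(g\bP,u)\in\bG/\bP\times V: g^{-1}u\in V_{\ge-s}(\lambda)\}.
\]
This is a vector bundle over $\bG/\bP$, so it is a smooth and geometrically
irreducible $\Q$-variety. The projection $\pi\colon W_{s,\lambda}\to V$ is
proper, and its image is $\bG\cdot V_{\ge-s}(\lambda)$.

\begin{prop}\label{prop:thin}
If $(s,\lambda)$ is critical, then $\pi$ is dominant and generically finite of
degree at least two. Consequently $\cE$ is thin.
\end{prop}

\begin{proof}
Let $v$ be as in Definition~\ref{def:pair}. The tangent space of
$W_{s,\lambda}$ at $(\bP,v)$ is $\fg_{<0}\oplus V_{\ge-s}$, and the
differential of $\pi$ is $(\xi,u)\mapsto\xi v+u$. This is bijective. So $\pi$
is \'etale at $(\bP,v)$, and hence dominant and generically finite.

Suppose that $\pi$ is birational. By Zariski's main theorem, its restriction to
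its \'etale locus is an open immersion. Composing $\pi^{-1}$ with the
projection to $\bG/\bP$, we obtain a map $\varphi$ that satisfies the
hypotheses of Lemma~\ref{lem:dominate} at $v$. We have
\[
\exp(T\lambda)w=e^{2T\rho(\lambda)}w,\qquad \exp(T\lambda)v=e^{-Ts}v.
\]
The lemma therefore gives $e^{2T\rho(\lambda)}\ll e^{-kTs}\le1$ for all
$T\ge0$. This is false, because $\rho(\lambda)>0$.

Finally, $\bG(\Q)\cdot V_{\ge-s}(\Q)$ lies in $\pi(W_{s,\lambda}(\Q))$. For a
degenerate pair it lies in a proper subvariety. There are only finitely many
varieties $W_{s,\lambda}$, so $\cE$ is thin.
\end{proof}

\subsection{A uniform gap}
If $(s_i,\lambda_i)\to(s,\lambda)$, then
\begin{equation}\label{eq:usc}
V_{\ge-s_i}(\lambda_i)\subset V_{\ge-s}(\lambda)\qquad\text{for all large }i,
\end{equation}
because the condition $\chi(\lambda)<-s$ is open.

\begin{prop}\label{prop:gap}
There is $\delta_0>0$ such that every pair satisfies
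\[
V_{\ge-s}(\lambda)(\Q)\subset\cE\qquad\text{or}\qquad
E(s,\lambda)\le-\delta_0\norm\lambda .
\]
\end{prop}

\begin{proof}
Otherwise, by homogeneity, there are pairs $(s_i,\lambda_i)$ with
$\norm{\lambda_i}=1$, with $E(s_i,\lambda_i)>-1/i$, and with
$V_{\ge-s_i}(\lambda_i)(\Q)\not\subset\cE$. They are not degenerate, so
$E(s_i,\lambda_i)\to0$ by Lemma~\ref{lem:excess}. For large $s$ and
$\norm\lambda=1$ we have $E(s,\lambda)=-2\rho(\lambda)$, which is bounded away
from $0$. So the $s_i$ are bounded, and a subsequence converges to a pair
$(s,\lambda)$ with $E(s,\lambda)=0$. By Lemma~\ref{lem:excess}, this pair is
degenerate or critical. Now \eqref{eq:usc} gives
$V_{\ge-s_i}(\lambda_i)(\Q)\subset\cE$ for large $i$, a contradiction.
\end{proof}

\section{Lattice points in the cusp}\label{sec:cusp}

In this section we show that the excess measures the contribution of the cusp,
both from above and from below.

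\subsection{Reduction theory}
Let $\Lambda^+\subset\fa^+$ be the set of non-negative integral combinations of
the basis dual to the simple roots. We use two standard facts
\cite[\S\S12--15]{Bor}.

\begin{enumerate}
\item[(R1)] There are a compact neighbourhood $C$ of $1$ in $G$ and a finite
set $\Sigma\subset\bG(\Q)$ such that $G/\Gamma$ is covered by the sets
\[
\cC(\lambda,\sigma)=C\exp(-\lambda)\sigma\Gamma/\Gamma,
\qquad\lambda\in\Lambda^+,\ \sigma\in\Sigma.
\]
\item[(R2)] For a fixed compact neighbourhood $O$ of $1$ in $G$ and a fixed
$\sigma\in\bG(\Q)$,
\[
\mu\bigl(O\exp(-\lambda)\sigma\Gamma/\Gamma\bigr)\asymp e^{-2\rho(\lambda)}
\qquad(\lambda\in\fa^+).
\]
\end{enumerate}
We recall how they arise. Let $P^1\subset\bP_0(\R)$ be the common kernel of the
squares of the rational characters. It is compact modulo its arithmetic
subgroups. In the coordinates $g=k\exp(-\lambda)u$, with $k$ in a suitable
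maximal compact subgroup and $u\in P^1$, Haar measure is
$e^{-2\rho(\lambda)}\,dk\,d\lambda\,du$. Conjugation by $\exp(-\lambda)$ keeps
bounded subsets of $P^1$ bounded, and small ones small, uniformly in
$\lambda\in\fa^+$. Then (R1) follows because finitely many rational translates
of a Siegel set cover $G/\Gamma$. The upper bound in (R2) follows from the
integration formula and the cocompactness in $P^1$. The lower bound follows
because a Siegel set maps to $G/\Gamma$ with fibres of bounded size.

For $R\ge1$, let $\cK_R$ be the union of the $\cC(\lambda,\sigma)$ with
$\norm\lambda\le R$. This set is compact.

\subsection{Upper bounds}
Fix a bounded set $B\subset V(\R)$.

\begin{lem}\label{lem:box}
There is $c_0\ge0$ with the following property. Let $X\ge1$, put
$s=\log X+c_0$, and let $\lambda\in\Lambda^+\setminus\{0\}$ and
$\sigma\in\Sigma$. If $g\in C\exp(-\lambda)\sigma$, $v\in\cL$ and $gv\in XB$,
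then $\sigma v\in V_{\ge-s}(\lambda)$. Moreover,
\[
\int_{\cC(\lambda,\sigma)}\Theta_\cL(x,XB)\,d\mu(x)\ll X^ne^{E(s,\lambda)} .
\]
\end{lem}

\begin{proof}
Choose a rational basis of $V$, consisting of vectors of weights
$\chi_1,\dots,\chi_n$, in which every $\sigma\cL$ has integral coordinates. The
set $C^{-1}B$ is bounded. So for a suitable $c_0$, the coordinates of
$u=\sigma v$ satisfy
\[
|u_i|\le e^{s+\chi_i(\lambda)}.
\]
If $\chi_i(\lambda)<-s$, this forces $u_i=0$, which proves the first assertion.
Since $\sum\chi_i=0$, the number of possible $u$ is at most
\[
\prod_{\chi_i(\lambda)\ge-s}3e^{s+\chi_i(\lambda)}
\le3^n\exp\bigl(ns+E(s,\lambda)+2\rho(\lambda)\bigr).
\]
The second assertion now follows from (R2).
\end{proof}

\begin{prop}\label{prop:tail}
There is $\delta_1=\delta_1(\bG,V)>0$ such that for all $X,R\ge1$,
\[
\int_{(G/\Gamma)\setminus\cK_R}
\bigl(\Theta_{\cL\setminus\cE}(x,XB)+X^n\bigr)\,d\mu(x)\ll X^ne^{-\delta_1R}.
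\]
\end{prop}

\begin{proof}
Let $\lambda\in\Lambda^+\setminus\{0\}$, and let $s$ be as in
Lemma~\ref{lem:box}. If $V_{\ge-s}(\lambda)(\Q)\subset\cE$, then
$\Theta_{\cL\setminus\cE}(\cdot,XB)$ vanishes on $\cC(\lambda,\sigma)$, because
$\cE$ is $\bG(\Q)$-stable. Otherwise its integral over $\cC(\lambda,\sigma)$ is
$O(X^ne^{-\delta_0\norm\lambda})$, by Lemma~\ref{lem:box} and
Proposition~\ref{prop:gap}. The constant function $X^n$ contributes
$O(X^ne^{-2\rho(\lambda)})$. Sum over $\sigma\in\Sigma$ and over
$\lambda\in\Lambda^+$ with $\norm\lambda>R$.
\end{proof}

\subsection{The contribution of a critical pair}
Let $(s,\lambda)$ be critical, and put $V'=V_{\ge-s}(\lambda)$ and
$n'=\dim V'$. The set $G\cdot V'(\R)$ is a cone. It has non-empty interior,
because $G\times V'(\R)\to V(\R)$ is a submersion at $(1,v)$, for $v$ as in
Definition~\ref{def:pair}.

\begin{prop}\label{prop:lower}
Let $\cL$ be a lattice, and let $Y\ne V$ be a $\bG$-stable closed subvariety.
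Let $B$ be a bounded semialgebraic set with $\vol(B\cap G\cdot V'(\R))>0$. Then
for all large $X$,
\[
\int_{G/\Gamma}\Theta_{(\cL\cap\cE)\setminus Y}(x,XB)\,d\mu(x)\gg X^n .
\]
If $s=0$, the integral is infinite.
\end{prop}

\begin{proof}
The boundary of $B$ has measure zero, and the integral does not change when $B$
is replaced by a $G$-translate. So we may assume that the interior of $B$ meets
$V'(\R)$. Since the pair is not degenerate, there is a polynomial $F$ that
vanishes on $Y$ but not on $V'$. Choose $v_*\in V'(\Q)$ in the interior of $B$
with $F(v_*)\neq0$.

We use coordinates in a basis of weight vectors lying in $\cL$, and the
associated supremum norm. Choose $\varepsilon>0$ and a compact neighbourhood
$O$ of $1$ such that $O\cdot\{u:\norm{u-v_*}\le\varepsilon\}\subset B$. For
$T\ge0$, consider the box
\[
Q_T=\{u\in V'(\R):\norm{X^{-1}\exp(-T\lambda)u-v_*}\le\varepsilon\}.
\]
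Every integral point of $Q_T$ with $F\ne0$ lies in $(\cL\cap\cE)\setminus Y$,
and is counted at every point of the set
$\Omega_T=O\exp(-T\lambda)\Gamma/\Gamma$. By (R2),
$\mu(\Omega_T)\asymp e^{-2T\rho(\lambda)}$.

The sides of $Q_T$ have lengths $2\varepsilon Xe^{T\chi_i(\lambda)}$, for those
$i$ with $\chi_i(\lambda)\ge-s$. Since $E(s,\lambda)=0$, these
$\chi_i(\lambda)$ have sum $2\rho(\lambda)+s(n-n')$. Hence the product of the
side lengths is
\begin{equation}\label{eq:sides}
\asymp X^ne^{2T\rho(\lambda)}(e^{Ts}/X)^{n-n'}.
\end{equation}
Recall also that a fixed non-zero polynomial vanishes on at most half of the
integral points of a box whose sides are all long enough.

Suppose first that $s=0$. All sides have length at least $2\varepsilon X$. So
for large $X$ the integral over $\Omega_T$ is $\gg X^{n'}$, uniformly in $T$.
As $\mu(\Omega_T)\to0$, the integrand is not integrable.

Now suppose that $s>0$. Choose an integer $q\ge1$ such that $qv_*$ is integral
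and $F(qv_*)\ne0$, and define $T$ by $e^{Ts}=X/q$. Let $v_{**}$ be the
component of $v_*$ in $V_{-s}$. Then
$X^{-1}\exp(-T\lambda)qv_{**}=v_{**}$, so $Q_T$ meets the affine space
$qv_{**}+V_{>-s}$. The polynomial $F$ is not identically zero on this space.
The sides of $Q_T$ in $V_{-s}$ have constant length, and the lengths of the
other sides tend to infinity with $X$. By \eqref{eq:sides}, this slice of $Q_T$
contains $\gg X^ne^{2T\rho(\lambda)}$ integral points with $F\ne0$. Integrate
over $\Omega_T$.
\end{proof}

\section{Sharp conditions for the mean value formula}

For the compact part of $G/\Gamma$ we need two classical estimates. Let
$T\ge2$.
\begin{enumerate}
\item[(D)] If $B'\subset V(\R)$ is a semialgebraic set of bounded complexity
contained in the ball of radius $T$, then
$\#(\cL\cap B')=\kappa\vol(B')+O(T^{n-1})$ \cite{DavL}.
\item[(C)] A thin set contains $O(T^{n-1/2}\log T)$ points of $\cL$ of norm at
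most $T$ \cite{Coh}, \cite[Chapter~13]{Ser}.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:mean}]
The set $\cE$ is thin by Proposition~\ref{prop:thin}. There is $b=b(\bG,V)>0$
such that every point of $\cK_R$ has a representative $g$ for which the
operator norm of $g^{-1}$ on $V$ is $O(e^{bR})$. The set $g^{-1}XB$ has volume
$\vol(B)X^n$. Its complexity is bounded independently of $g$ and $X$, and it
lies in a ball of radius $O(e^{bR}X)$. By (D) and (C),
\[
\Theta_{\cL\setminus Z}(x,XB)=\kappa\vol(B)X^n+O\bigl((e^{bR}X)^{n-1/3}\bigr)
\qquad(x\in\cK_R).
\]
Choose $\eta>0$ with $(1+b\eta)(n-\frac13)\le n-\frac14$, and take
$R=1+\eta\log X$. Then $\cK_R$ contributes $O(X^{n-1/4})$ to the integral in
the theorem. Since $Z\supset\cE$, Proposition~\ref{prop:tail} shows that the
complement contributes $O(X^{n-\eta\delta_1})$.
\end{proof}

Let $Y_0$ be the union of the varieties $\bG\cdot V_{\ge-s}(\lambda)$ over all
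degenerate pairs. It is a $\bG$-stable closed subvariety, and $Y_0\ne V$.

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
If no pair is critical, then $\cE\subset Y_0(\Q)$, and (1) follows from
Theorem~\ref{thm:mean}.

Conversely, suppose that some pair is critical, and let $Y\ne V$ be any
$\bG$-stable closed subvariety. We have
\[
\Theta_{\cL\setminus Y}=\Theta_{\cL\setminus(Y\cup\cE)}
+\Theta_{(\cL\cap\cE)\setminus Y}.
\]
By Theorem~\ref{thm:mean}, the integral of the first term is asymptotic to
$\kappa\vol(B)X^n$. Since $B$ is a neighbourhood of $0$,
Proposition~\ref{prop:lower} applies, and the integral of the second term is
$\gg X^n$. So (1) fails.
\end{proof}

\section{Counting orbits}

In this section we choose $B$ so that each orbit is counted with the correct
weight. We begin with the facts that we need from the theory of Kempf and Ness
\cite{KN,RS}.

\begin{lem}\label{lem:KN}
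For $v\in V^{\mathrm{st}}(\R)$, the function $g\mapsto\norm{gv}$ is proper, and
it attains its minimum on a single coset $Kg_v$. Moreover
$\norm{g_vv}\ll H(v)$.
\end{lem}

\begin{proof}
The orbit map of a stable vector is a finite morphism to $V$, so the function
is proper and has a minimum. Suppose that $u$ and $k\exp(\xi)u$ both have
minimal norm in $Gv$, where $k\in K$ and $\xi\in\mathfrak p$. The function
$T\mapsto\norm{\exp(T\xi)u}^2$ is strictly convex unless $\xi u=0$, and it is
minimal at both $T=0$ and $T=1$. So $\xi u=0$, and $\xi=0$ because $u$ is
stable.

The unit vectors $u$ with $\norm{gu}\ge1$ for all $g\in G$ form a compact set.
If $H(u)=0$, then $u$ is unstable, and by Kempf's theorem
\cite[Theorem~4.2]{Kem} some cocharacter defined over $\R$ drives $u$ to $0$.
So $H$ is bounded below by a positive constant on this compact set. The last
assertion follows because $H$ is invariant and homogeneous.
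\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:orbits}]
Let $m$ be the Haar measure on $G$ that induces $\mu$. Give $\fg(\R)$ the
Euclidean norm attached to the Cartan decomposition. For $\varepsilon>0$, put
\[
D=\{g\in G:\norm{\Ad g^{\pm1}}\le1+\varepsilon\},\qquad
B=\{v\in\cR:g_v\in D\}.
\]
The set $D$ is a compact, symmetric, semialgebraic neighbourhood of $K$ with
$KD=D$, and it shrinks to $K$ as $\varepsilon\to0$. The set $B$ is
semialgebraic by the Tarski--Seidenberg theorem, and bounded by
Lemma~\ref{lem:KN}.

We have $Kg_{gv}=Kg_vg^{-1}$. So the set $\{g:gv\in XB\}$ equals $Dg_v$ if
$v\in X\cR$, and it is empty otherwise. In particular, countably many
translates of $B$ cover $\cR$, and $\vol(B)>0$. Let $A\subset\cL$ be
$\Gamma$-stable, and let $\psi\ge0$ be a bounded measurable function on
$G/\Gamma$. Unfolding gives
\begin{equation}\label{eq:unfold}
\int_{G/\Gamma}\psi(x)\Theta_A(x,XB)\,d\mu(x)
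=\sum_{v\in\Gamma\backslash(A\cap X\cR)}\frac1{|\Gamma_v|}
\int_D\psi(hg_v\Gamma)\,dm(h).
\end{equation}
For $\psi=1$ the right side is $m(D)N_A(X\cR)$.

(1) Theorem~\ref{thm:mean} gives the asymptotic formula, with
\begin{equation}\label{eq:const}
c(\cR)=\vol(B)/m(D).
\end{equation}
Since the count does not involve $\varepsilon$, neither does this ratio. Now
let $\psi$ be continuous, compactly supported and $K$-invariant, and let
$A=\cL\setminus Z$. By Theorem~\ref{thm:mean}, the left side of
\eqref{eq:unfold} is $m(D)N_A(X\cR)(\int\psi\,d\mu+o(1))$. As
$\varepsilon\to0$, the supremum of $|\psi(hx)-\psi(x)|$ over $h\in D$ and
$x\in G/\Gamma$ tends to $0$. Letting first $X\to\infty$ and then
$\varepsilon\to0$ proves the equidistribution.

(2) We claim that $\norm\lambda\ll s$ for all non-degenerate pairs. If not,
then by homogeneity and \eqref{eq:usc} some pair $(0,\lambda)$ is
non-degenerate. So $V_{\ge0}(\lambda)$ contains a real stable vector $v$. But
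then $\exp(-T\lambda)v$ is bounded as $T\to\infty$, contrary to
Lemma~\ref{lem:KN}.

By the claim and Lemma~\ref{lem:box}, the function
$\Theta_{\cL\setminus Y_0}(\cdot,XB)$ vanishes on all but
$O((\log X)^{\dim\bS})$ of the sets $\cC(\lambda,\sigma)$. Its integral over
each of the others is $O(X^n)$. This is clear for $\lambda=0$, and follows from
Lemmas~\ref{lem:box} and \ref{lem:excess} for $\lambda\ne0$. Now apply
\eqref{eq:unfold}.

(3) Let $V'$ belong to a critical pair. The cone $G\cdot V'(\R)$ has non-empty
interior, so it meets $\cR$ in a set of positive measure. It is $G$-stable, so
it also meets $B$ in a set of positive measure. Apply
Proposition~\ref{prop:lower} and \eqref{eq:unfold}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:phv}]
The $\bG$-orbits in the closed set $\{F=F(v_0)\}$ are scalar multiples of one
another. They have equal dimensions, and so they are closed. Hence the
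stabilizer of $v_0$ is reductive, by Matsushima's criterion, and $G_{v_0}$ is
unimodular. Let $\nu$ be the quotient measure on $Gv_0=G/G_{v_0}$.

Let $B_0$ be a compact semialgebraic neighbourhood of $v_0$ in $Gv_0$, and put
$B=(0,1]\cdot B_0$. Since $\cO$ is open, $\vol(B)>0$. By unfolding, the orbit
of $v\in\cO$ contributes $\nu(B_0)\vol(G_v/\Gamma_v)$ to
$\int\Theta(x,XB)\,d\mu$ if $|F(v)|\le X^{\deg F}$. All other orbits contribute
nothing. Now apply Theorem~\ref{thm:mean}.
\end{proof}

\section{Plane curves}

Let $V$ be the space of ternary forms of degree $d$, let $\Gamma=\SL_3(\Z)$,
and let $\Delta$ be the discriminant. Smooth forms are stable, and $\PGL_3$
acts properly on the space of smooth curves
\cite[Proposition~4.2 and Corollary~2.5]{MFK}. We write elements of $\fa$ as
$(t_1,t_2,t_3)$ with $t_1+t_2+t_3=0$. We choose conventions so that
$x^iy^jz^l$ has weight $it_1+jt_2+lt_3$ and $\fa^+=\{t_1\le t_2\le t_3\}$.

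\subsection{Interpretation of the exceptional set}

\begin{lem}\label{lem:flex}
There is a critical pair. A smooth form lies in $\cE$ if and only if its curve
has a rational flex.
\end{lem}

\begin{proof}
For a pair $(s,\lambda)$, let $M$ be the set of monomials of weight less than
$-s$. It is closed under replacing a factor $z$ by $y$, or a factor $y$ by $x$.
So if $|M|\ge3$, then $M$ contains one of
\[
M_1=\{x^d,x^{d-1}y,x^{d-1}z\},\qquad M_2=\{x^d,x^{d-1}y,x^{d-2}y^2\}.
\]
In the first case every form in $V_{\ge-s}$ is singular at $(1:0:0)$. In the
second case every smooth form in $V_{\ge-s}$ has a flex there.

If $|M|\le2$, then $M\subset M_2$. The pair is not degenerate, since every
smooth curve has a flex over $\C$. If it were critical, we would have
$|M|=\dim\fg_{<0}\ge2$. This forces $M=\{x^d,x^{d-1}y\}$, and $t_1=t_2$ or
$t_2=t_3$. But then $x^{d-1}y$ has the same weight as $x^{d-2}y^2$ or as
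$x^{d-1}z$, a contradiction. So every smooth form in $\cE$ has a rational flex.

Finally, take $\lambda=(-4,-1,5)$ and $s=4d-9$. The weight of $x^iy^jz^l$ is
$-4d+3j+9l$. Hence $M=M_2$, the pair is not degenerate, and
\[
E(s,\lambda)=(9+6+3)-(3+6+9)=0.
\]
By Lemma~\ref{lem:excess}, the pair is critical. As $\SL_3(\Q)$ is transitive
on rational flags, every smooth form with a rational flex lies in $\cE$.
\end{proof}

Part (1) of Theorem~\ref{thm:curves} follows from this lemma and
Theorem~\ref{thm:orbits}. From now on $d\ge4$, and $\cR$ is the set of real
smooth forms of height at most $1$.

\subsection{Minimal equations}
An invariant $I$ of degree $k$ satisfies
\begin{equation}\label{eq:inv}
I(a\cdot f\circ g)=a^k(\det g)^{kd/3}I(f)
\qquad(a\in\mathbb G_m,\ g\in\GL_3).
\end{equation}
So among the integral equations of a given class of curves, those of least
height are those of least $|\Delta|$. We call them \emph{minimal}.

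Let $f\in V(\Q_p)$ be smooth, and let $L\subset\Q_p^3$ be a lattice. Write $f$
in a basis of $L$ and scale it to be primitive. Let $\ell_p(f,L)\ge0$ be the
valuation of the discriminant of the result. This depends only on the homothety
class of $L$. Call a class \emph{optimal} if it minimizes $\ell_p(f,\cdot)$.

By properness, only finitely many classes satisfy a given bound on
$\ell_p(f,\cdot)$ for some $f$ in a given compact set of smooth forms. So the
set of optimal classes is finite and locally constant in $f$. Let $m_p(f)$ be
its size. For $f\in V(\Z_p)$, put $w_p(f)=1/m_p(f)$ if $f$ is smooth and
primitive and $\Z_p^3$ is optimal, and put $w_p(f)=0$ otherwise. Then $w_p$ is
$\GL_3(\Z_p)$-invariant, and locally constant outside the closed null set
$\{\Delta=0\}$. It is not identically zero on the smooth forms, so
$\int w_p>0$.

Let $U\subset V$ be the subspace on which the coefficients of
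\begin{equation}\label{eq:five}
x^d,\quad x^{d-1}y,\quad x^{d-1}z,\quad x^{d-2}y^2,\quad x^{d-2}yz
\end{equation}
vanish. Call $f\in V(\Z_p)$ \emph{bad at $p$} if its reduction lies in
$\GL_3(\F_p)\cdot U(\F_p)$.

\begin{lem}\label{lem:bad}
If $f\in V(\Z_p)$ is smooth and is not bad at $p$, then $w_p(f)=1$.
\end{lem}

\begin{proof}
The form is primitive, since $0\in U$. Suppose that
$\ell_p(f,L)\le\ell_p(f,\Z_p^3)$ for a lattice $L$ not homothetic to $\Z_p^3$.
After a change of basis in $\GL_3(\Z_p)$, we have
$L=\bigoplus p^{a_i}\Z_p$, where $a_1\le a_2\le a_3$ and $a_1<a_3$. Let
$\bar a$ be the mean of the $a_i$, and put $t_i=a_i-\bar a$.

Let $p^k$ be the content of $f(p^{a_1}x,p^{a_2}y,p^{a_3}z)$. By
\eqref{eq:inv}, our assumption says that $k\ge d\bar a$. So $p$ divides the
coefficient in $f$ of every monomial of negative weight with respect to
$(t_1,t_2,t_3)$. The monomial $x^{d-2}yz$ has weight $(d-3)t_1<0$, and the
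other monomials in \eqref{eq:five} have weight at most this. Hence $f$ is bad
at $p$.
\end{proof}

The subspace $U$ has codimension $5$. It is stable under a Borel subgroup, and
the flag variety has dimension $3$. Therefore $O(p^{n-2})$ residue classes are
bad, and $\int w_p=1-O(p^{-2})$. Moreover, the bad residue classes lie on a
closed subscheme of $\mathbb A^n_\Z$ whose generic fibre has codimension at
least two. Let $A_M$ be the set of integral forms that are bad at some prime
$p>M$. Ekedahl's sieve \cite{Eke}, \cite[Theorem~3.3]{Bha14} then gives
\begin{equation}\label{eq:sieve}
\lim_{M\to\infty}\limsup_{T\to\infty}T^{-n}\#\{f\in A_M:\norm f\le T\}=0 .
\end{equation}

\subsection{Proof of Theorem~\ref{thm:curves}(2)}
A general plane curve of degree $d\ge4$ has trivial stabilizer in $\PGL_3$
\cite{Poo}. So the rational forms that are singular or have a non-trivial
stabilizer form a thin set. Let $Z$ be its union with $\cE$. Apply
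Theorem~\ref{thm:orbits}(1) to $\cE$ and to $Z$, and subtract. Since finite
subgroups of $\Gamma$ have bounded order, only $O(X^{n-\delta})$ of the classes
to be counted have a non-trivial stabilizer. We may ignore them.

Let $C$ be a smooth curve with trivial stabilizer and with equation $f$.
Homothety classes of lattices in $\Q^3$ correspond to families of local
homothety classes, almost all of them standard. So the minimal equations for
the class of $C$ form exactly $\prod_pm_p(f)$ orbits under
$\{\pm1\}\times\GL_3(\Z)$. Each of these is the union of two free
$\Gamma$-orbits, interchanged by $-1$. The function $w=\prod_pw_p$ equals
$\prod_pm_p(f)^{-1}$ on the minimal equations and vanishes on the others. By
Lemma~\ref{lem:flex}, the number that we want is therefore
\[
\tfrac12S(w)+O(X^{n-\delta}),\qquad\text{where}\qquad
S(w)=\sum_{f\in\Gamma\backslash((V(\Z)\setminus Z)\cap X\cR)}w(f).
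\]

Put $w^M=\prod_{p\le M}w_p$. Take the infimum and the supremum of $w^M$ on the
residue classes to a large modulus. This places $w^M$ between two periodic
$\Gamma$-invariant functions whose means are arbitrarily close to
$\prod_{p\le M}\int w_p$. Normalize $\vol$ so that $V(\Z)$ has density $1$, and
apply Theorem~\ref{thm:orbits}(1) to the level sets of these two functions. We
obtain
\[
\lim_{X\to\infty}X^{-n}S(w^M)=c(\cR)\prod_{p\le M}\int w_p .
\]

By Lemma~\ref{lem:bad},
\[
0\le S(w^M)-S(w)\le N_{A_M\setminus\cE}(X\cR).
\]
We estimate the right side by \eqref{eq:unfold}. The complement of $\cK_R$
contributes $O(X^ne^{-\delta_1R})$, uniformly in $M$, by
Proposition~\ref{prop:tail}. At the points of $\cK_R$, the forms that are
counted lie in a ball of radius $O_R(X)$, so \eqref{eq:sieve} applies. Divide
by $X^n$, and let $X$, then $M$, then $R$ tend to infinity. We conclude that
the number of classes is asymptotic to $c_dX^n$, where
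\[
c_d=\tfrac12\,c(\cR)\prod_p\int_{V(\Z_p)}w_p .
\]
Every factor is positive and $\int w_p=1-O(p^{-2})$, so $c_d>0$. \qed

\end{document}
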